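\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Long-Time Asymptotics for Nonintegrable Defocusing Schr\"odinger Equations with Arbitrary Finite-Energy Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large-$t$ behavior of every $H^1$ solution of $\ii q_t+q_{xx}=F(|q|^2)q$ on the line, where $F$ is any nondecreasing $C^2$ function with $F(0)=0$ and $F'(0)>0$. The cubic-quintic and saturable equations are included. No integrability, smallness, or spatial weight is assumed. The rescaled amplitude converges strongly in $L^2$, and the phase rotates at the logarithmic rate found by Zakharov and Manakov for the cubic equation. The main step shows that the Zakharov-Shabat scattering data have finite total variation along the nonintegrable flow.
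\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the limit $t\to+\infty$ in the Cauchy problem
\begin{equation}\label{eq:NLS}
\ii\frac{\partial q}{\partial t}+\frac{\partial^2q}{\partial x^2}=F(|q|^2)q,\qquad q(x,0)=q_0(x),\quad x\in\R,
\end{equation}
for a nonlinearity that is defocusing, and cubic at small amplitude:
\begin{equation}\label{eq:F}
F\in C^2([0,\infty)),\qquad F(0)=0,\qquad F'(0)=2,\qquad F'\ge0.
\end{equation}
The value $F'(0)=2$ is only a normalization. The choice $F(\rho)=2\rho$ gives the integrable nonlinear Schr\"odinger (NLS) equation. Other standard choices, such as $2\rho+\varepsilon\rho^2$ with $\varepsilon>0$ and $2\rho/(1+\rho)$, have no known Lax pair. For $q_0\in H^1(\R)$ there is a unique solution $q\in C(\R;H^1)$. It depends continuously on $q_0$ and conserves
\[
M=\int|q|^2\,\dd x,\qquad E=\int\big(|q_x|^2+G(|q|^2)\big)\,\dd x,\qquad G(\rho):=\int_0^\rho F(s)\,\dd s;
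\]
see \cite{Caz}. The expected asymptotic form is
\begin{equation}\label{eq:form}
q(x,t)=\sqrt{\frac{\nu_+(k_0)}{2t}}\,\exp\Big(\ii\frac{x^2}{4t}-\ii\nu_+(k_0)\ln t+\ii\vartheta\Big)+\mathcal E(x,t),\qquad k_0:=-\frac{x}{2t},
\end{equation}
with an amplitude profile $\nu_+\ge0$, a real phase $\vartheta$, and a small error $\mathcal E$.

For the integrable equation, the amplitude in \eqref{eq:form} was found by Segur and Ablowitz \cite{SA} and the phase by Zakharov and Manakov \cite{ZM}. Its \cite{Its} linked the formula to parabolic cylinder functions, and Deift and Zhou proved it by nonlinear steepest descent \cite{DZ94}. Later work lowered the assumptions on the data. Deift and Zhou \cite{DZ03} treated $q_0\in H^1$ with $xq_0\in L^2$. In the same class Dieng, McLaughlin, and Miller \cite{DMM} obtained $\mathcal E=\mathcal O(t^{-3/4})$ by a $\overline\partial$ method. Recently Chen \cite{Chen} removed the weight, and obtained an $L^2$ asymptotic representation for all $q_0\in L^2$. He also showed that the classical ansatz, with a profile independent of $t$, can fail without a weight.

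For nonintegrable equations the known asymptotic formul\ae\ require localized data. Small weighted data were treated by Hayashi and Naumkin \cite{HN} and by Lindblad and Soffer \cite{LS}, among others. In their perturbation theory for integrable systems on the line, Deift and Zhou \cite{DZ02} treated $F(\rho)=2\rho+\varepsilon\rho^{\ell/2}$ with $\ell>7/2$. There $q_0\in H^1$, $xq_0\in L^2$, and $\varepsilon$ is small in terms of the data. Without a weight one has global space-time estimates, due to Planchon and Vega \cite{PV}, to Colliander, Grillakis, and Tzirakis \cite{CGT}, and, for small solutions of general cubic flows, to Ifrim and Tataru \cite{IT}. These estimates show that solutions disperse, but they do not produce an asymptotic profile.

We prove \eqref{eq:form} for all equations \eqref{eq:NLS}--\eqref{eq:F} and all data of finite energy. Put
\[
w(k,t):=t^{1/2}\ee^{-\ii tk^2}q(-2tk,t),\qquad \hat q(k,t):=\int\ee^{\ii kx}q(x,t)\,\dd x .
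\]
Let $r(k,t)$ be the Zakharov-Shabat reflection coefficient of the potential $q(\cdot,t)$; see Section~\ref{sec:scat}. (Our $k$ is twice the variable $z$ of \cite{DMM}.) Since $|q|^2\le\sqrt{ME}$, the size of the nonintegrable part of the equation is measured by
\[
\varepsilon:=\max\{|F''(\rho)|:0\le\rho\le\sqrt{ME}\}.
\]

\begin{thm}\label{thm:main}
Assume \eqref{eq:F} and let $q_0\in H^1(\R)$. As $t\to+\infty$, the function $\ee^{-\ii k^2t}r(k,t)$ converges in measure to a limit $r_+(k)$ with $\|r_+-r(\cdot,0)\|_{L^1(\R)}\le C\varepsilon$. The function
\[
\nu_+(k):=-\frac1{2\pi}\ln(1-|r_+(k)|^2)
\]
satisfies $\int\nu_+\,\dd k=M$, and the following limits hold in $L^2(\R,\dd k)$:
\begin{itemize}
\item[(a)] $|w(k,t)|\to\sqrt{\nu_+(k)/2}$;
\item[(b)] $w(k+ht^{-1/2},t)-w(k,t)\to0$ for each $h\in\R$, and $w(k,t)-(4\pi\ii)^{-1/2}\ee^{\ii k^2t}\hat q(k,t)\to0$;
\item[(c)] $w(k,\lambda t)-\ee^{-\ii\nu_+(k)\ln\lambda}w(k,t)\to0$ for each $\lambda>0$.
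\end{itemize}
\end{thm}

The constant $C$ is specified at the start of Section~\ref{sec:linear}. We comment on the scope of the result.
\begin{itemize}
\item By (a), formula \eqref{eq:form} holds with $\|\mathcal E(\cdot,t)\|_{L^2}\to0$ and $\vartheta=\vartheta(k_0,t)$. By (b) and (c), $\ee^{\ii\vartheta}$ is asymptotically constant when $k_0$ changes by $\mathcal O(t^{-1/2})$ or $t$ changes by a fixed factor. In particular, no nonzero solution is asymptotically free.
\item The momentum distribution converges strongly: $|\hat q(\cdot,t)|^2\to2\pi\nu_+$ in $L^1$. No mass concentrates on a null set of velocities.
\item Neither $\varepsilon$ nor $q_0$ needs to be small. When $\varepsilon$ is small, the scattering data stay within $\mathcal O(\varepsilon)$ of their integrable evolution for all time, uniformly on bounded subsets of $H^1$; see \eqref{eq:BV}.
\item We give no rate of convergence and no formula for $\vartheta$. Chen's example shows that a $t$-independent phase is too much to ask, even if $\varepsilon=0$. For $\varepsilon=0$ the amplitude statement is contained in \cite{Chen}; our proof does not use that paper.
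\end{itemize}

The proof has three new steps. First, an interaction Morawetz inequality is localized at the length scale on which the solution is nonlinear. Second, this inequality bounds the total variation of the scattering data, and Hardy space theory then shows that no mass is lost in the limit. Third, the Riemann-Hilbert problem is analyzed by compactness at almost every stationary phase point, in place of contour deformation.

Several ingredients are classical. The Morawetz inequality without localization is from \cite{PV,CGT}. Evolution equations for perturbed scattering data go back to Kaup \cite{Kaup} and are the starting point of \cite{DZ02}. Bounding the variation of a scattering matrix by the spectral density is an idea from trace-class theory \cite{BK}. Passing from weak to strong asymptotics by a sum rule is familiar in Szeg\H o theory \cite{PY}.

\section{The corresponding estimate for the Fourier transform}\label{sec:linear}

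Write $F(\rho)=2\rho+V(\rho)$ and $P(\rho):=\rho F(\rho)-G(\rho)=\int_0^\rho sF'(s)\,\dd s$. On $[0,\sqrt{ME}]$ we have
\[
|V(\rho)|\le\varepsilon\rho^2,\qquad|V'(\rho)|\le\varepsilon\rho,\qquad P(\rho)\ge c_0\rho^2
\]
for some $c_0>0$. Constants $C$ may depend on upper bounds for $M$, $E$, and $1/c_0$. We assume $q_0\ne0$.

Call a solution \emph{regular} if $q\in C(\R;H^2)\cap C^1(\R;L^2)$ and $xq\in C(\R;L^2)$. Data in $C_c^\infty$ give regular solutions \cite{Caz}. Every $H^1$ solution is therefore a limit of regular ones in $H^1$, locally uniformly in $t$.

In this section we show that the Fourier transform of the perturbation $V(|q|^2)q$ lies in $L^1(\dd k\,\dd t)$. The same estimates will serve for the scattering transform in Section~\ref{sec:proof}.

Let $\rho=|q|^2$ and $p=\im(\bar qq_x)$. A prime on $q$ or $\rho$ denotes an $x$-derivative, and $u^*$ is the uncentered Hardy-Littlewood maximal function of $u$. Regular solutions satisfy
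\begin{equation}\label{eq:cons}
\rho_t+2p_x=0,\qquad p_t+\Pi_x=0,\qquad\Pi:=2|q'|^2+P(\rho)-\tfrac12\rho''.
\end{equation}
Double integrals in this section are over $x_1<x_2$, and subscripts $1,2$ denote evaluation at $x_1,x_2$. Set
\[
\ell:=x_2-x_1,\qquad m:=\int_{x_1}^{x_2}\rho\,\dd x,\qquad\tau:=\ell m,\qquad W:=q_1'q_2-q_1q_2',
\]
\[
\mathcal D(q):=\int(\rho'^2+\rho^3)\,\dd x+\iint_{\tau\le1}m|W|^2\,\dd x_1\dd x_2 .
\]
The last term measures the spread of velocities over the intervals on which the cubic interaction is of order one.

\begin{prop}\label{prop:Mor}
There is a continuous functional $\mathcal J$ on $H^1$ such that $|\mathcal J(q(t))|\le C$ and $\frac{\dd}{\dd t}\mathcal J(q(t))\ge\mathcal D(q(t))$ for regular solutions.
\end{prop}

\begin{proof}
For a bounded smooth function $\phi$ let $I_\phi:=\iint\phi(\tau)(\rho_1p_2-p_1\rho_2)$. This is continuous on $H^1$, and $|I_\phi|\le\|\phi\|_\infty M^{3/2}E^{1/2}$. For $\phi\equiv1$, \eqref{eq:cons} and the identity $\rho|q'|^2=p^2+\frac14\rho'^2$ give the classical formula
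\begin{equation}\label{eq:I1}
\dot I_1=2\int(\rho\Pi-2p^2)\,\dd x=2\int\big(\rho'^2+\rho P(\rho)\big)\,\dd x .
\end{equation}

Now choose $\phi$ with $\phi(0)=0$, $\phi'\ge0$, $\phi'=1$ on $[0,1]$, and $\phi'=0$ on $[2,\infty)$. We have $\tau_t=-2\ell(p_2-p_1)$, $\partial_1\tau=-(m+\ell\rho_1)$, and $\partial_2\tau=m+\ell\rho_2$. The function $\Phi:=\phi(\tau)$ and its gradient vanish on the diagonal. So \eqref{eq:cons} gives
\[
\dot I_\phi=\iint\phi'(\tau)\Big\{m\big[\rho_2\Pi_1+\rho_1\Pi_2-4p_1p_2\big]+\ell\big[\rho_2(\rho_1\Pi_1-2p_1^2)+\rho_1(\rho_2\Pi_2-2p_2^2)\big]\Big\}.
\]
We use $P\ge0$, $\rho|q'|^2\ge p^2$, and
\[
2\rho_2|q_1'|^2+2\rho_1|q_2'|^2-4p_1p_2=2|W|^2+\rho_1'\rho_2'.
\]
After integrating the terms with $\rho''$ by parts, we obtain
\begin{equation}\label{eq:Iphi}
\dot I_\phi\ge2\iint\phi'(\tau)m|W|^2+\iint\phi'(\tau)m\rho_1'\rho_2'+\frac12\iint\big(\rho_1\rho_2'\,\partial_2^2\Phi-\rho_2\rho_1'\,\partial_1^2\Phi\big).
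\end{equation}

Fix $x_1$ and restrict $x_2$ to the interval on which $\tau\le2$. There
\begin{equation}\label{eq:three}
\int(m+\ell\rho_2)\,\dd x_2\le2,\qquad m^2\le2\rho^*(x_1),\qquad\ell\rho_1^2\le2\rho_1^{3/2}+8(\rho')^*(x_1).
\end{equation}
The first bound holds because the integrand is $\partial_2\tau$, and the second because $m^2=\tau m/\ell$. If $\ell\rho_1\le2m$, then $\ell^2\rho_1\le4$ and the third bound follows. Otherwise put $h=2m/\rho_1<\ell$. Averaging over $[x_1,x_1+h]$ gives $\rho_1\le m/h+h(\rho')^*(x_1)$, so $\rho_1^2\le4m(\rho')^*(x_1)$, and the third bound follows again.

Since
\[
\partial_1^2\Phi=\phi''(\tau)(m+\ell\rho_1)^2+\phi'(\tau)(2\rho_1-\ell\rho_1')
\]
and $\int\rho_2\,\dd x_2=\max m$, the bounds \eqref{eq:three} imply
\[
\int\phi'(\tau)m\,\dd x_2\le C,\qquad\int|\partial_1^2\Phi|\rho_2\,\dd x_2\le C\big(\rho^*(x_1)^{3/2}+(\rho')^*(x_1)\big).
\]
The same estimates hold with $x_1$ and $x_2$ interchanged. By Cauchy-Schwarz and the maximal theorem, the last two integrals in \eqref{eq:Iphi} are bounded by $C\int(\rho'^2+\rho^3)$. In view of \eqref{eq:I1}, we may take $\mathcal J=I_\phi+C_0I_1$ with $C_0$ large.
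\end{proof}

Next we cut the perturbation into pieces, each with its own length scale and velocity.

\begin{lemma}\label{lem:pieces}
Fix $t$. There are a locally finite family of intervals $J$, with centers $x_J$ and lengths $\mu_J$, real numbers $\xi_J$, and real functions $V_J\in H^1$ supported in $J$, such that
\begin{equation}\label{eq:mu}
\sum_JV_J=V(\rho),\qquad\mu_J\int_{x_J-\mu_J}^{x_J+\mu_J}\rho\,\dd x=1,
\end{equation}
and the functions $g_J:=V_Jq$ satisfy
\begin{equation}\label{eq:pieces}
\sum_J\|g_J\|_{L^2}^{1/2}\,\|g_J'-\ii\xi_Jg_J\|_{L^2}^{1/2}\le C\varepsilon\,\mathcal D(q).
\end{equation}
\end{lemma}

\begin{proof}
Define $\mu(x)$ by $\mu\int_{x-\mu}^{x+\mu}\rho=1$. Comparing nested intervals shows that $\mu$ is $1$-Lipschitz, and $\mu\ge1/M$. Whitney's construction gives intervals $J$ of length $\mu_J=\mu(x_J)$ with bounded overlap, and a subordinate partition of unity $\chi_J$ with $|\chi_J'|\le C/\mu_J$. Put $V_J=\chi_JV(\rho)$ and $m_J=\int_J\rho$. We may ignore the intervals with $m_J=0$. Let
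\[
B_J:=\int_J\big(\rho'^2+(\rho^*)^3\big)\,\dd x+\iint_{J\times J}m|W|^2 .
\]
On $J\times J$ we have $\tau\le1$, so $\sum_JB_J\le C\mathcal D(q)$ by the maximal theorem. We claim that, for a suitable $\xi_J$,
\begin{equation}\label{eq:local}
m_J\le\mu_J^{-1}\le CB_J^{1/5},\qquad\|\rho\|_{L^\infty(J)}^3\le Cm_JB_J,\qquad m_J^2\|q'-\ii\xi_Jq\|_{L^2(J)}^2\le CB_J .
\end{equation}
The first bound holds because $\rho^*\ge\frac12\mu_J^{-2}$ on $J$. The second follows from the first and the Gagliardo-Nirenberg inequality $\|\rho\|^3_{L^\infty(J)}\le Cm_J\int_J\rho'^2+C(m_J/\mu_J)^3$.

For the third, regard $z=q'/q$ as a function on $J$ with the measure $\dd\sigma=\rho\,\dd x$. As $q'=0$ almost everywhere on $\{q=0\}$, we have $|W|^2\dd x_1\dd x_2=|z_1-z_2|^2\dd\sigma_1\dd\sigma_2$. Given $x_1$ and $x_2$, consider the points $x_3\in J$ that are separated from each of them by mass at least $m_J/8$. These points carry at least half of the mass of $J$. Average the inequality $|z_1-z_2|^2\le2|z_1-z_3|^2+2|z_2-z_3|^2$ over such $x_3$, and integrate in $x_1,x_2$. If $c$ is the $\sigma$-mean of $z$, this yields
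\[
m_J^2\|q'-cq\|^2_{L^2(J)}=m_J\iint_{J\times J}|z_1-z_2|^2\,\dd\sigma_1\dd\sigma_2\le CB_J .
\]
Also $m_J\re c=\frac12\int_J\rho'$, so $m_J^3(\re c)^2\le m_J\mu_J\int_J\rho'^2\le B_J$. Thus $\xi_J=\im c$ gives the third bound.

From \eqref{eq:local} we get $\|g_J\|_{L^2}\le C\varepsilon m_J^{7/6}B_J^{2/3}$. Differentiating $\chi_J$, $V(\rho)$, and $q$ in turn,
\[
\|g_J'-\ii\xi_Jg_J\|_{L^2}\le C\varepsilon\big(\mu_J^{-1}m_J^{7/6}B_J^{2/3}+m_J^{1/2}B_J+m_J^{-1/3}B_J^{7/6}\big)\le C\varepsilon m_J^{-1/3}B_J^{7/6}.
\]
The product of the two norms is at most $C\varepsilon^2m_J^{5/6}B_J^{11/6}\le C\varepsilon^2B_J^2$. Take square roots and sum over $J$.
\end{proof}

For any function $\Xi$ and any $\xi\in\R$, Cauchy-Schwarz gives
\begin{equation}\label{eq:Carlson}
\|\Xi\|_{L^1}\le C\|\Xi\|_{L^2}^{1/2}\|(k+\xi)\Xi\|_{L^2}^{1/2}.
\end{equation}
Taking $\Xi=\hat g_J$ and using the two results above, we find that $\iint|\widehat{Vq}|\,\dd k\,\dd t\le C\varepsilon$. If the cubic term were absent, this would make $\ee^{\ii k^2t}\hat q$ converge. The cubic term is not integrable in time. We remove it by replacing the Fourier transform with the scattering transform.

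\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Section~\ref{sec:scat} collects what we need from scattering theory. Section~\ref{sec:var} transfers the estimate just proved to the scattering data, and Section~\ref{sec:limit} deduces their convergence. In Section~\ref{sec:PC} we recover the potential from the data, which proves (a) and (b). Part (c) is proved in Section~\ref{sec:phase}.

\subsection{The scattering transform}\label{sec:scat}
The Lax pair of the cubic equation is $\psi_x=\mathbf A\psi$, $\psi_t=\mathbf B\psi$, where
\[
\mathbf A=\begin{pmatrix}-\ii k/2&q\\\bar q&\ii k/2\end{pmatrix},\qquad
\mathbf B=\begin{pmatrix}-\ii k^2/2-\ii|q|^2&kq+\ii q_x\\k\bar q-\ii\bar q_x&\ii k^2/2+\ii|q|^2\end{pmatrix}.
\]
From now on subscripts $1,2$ denote vector components, and $\sigma_1,\sigma_3$ are the Pauli matrices. We recall some standard facts for $q\in L^1\cap L^2$; see \cite{FT}.

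For $\im k\ge0$ the equation $\psi_x=\mathbf A\psi$ has Jost solutions
\[
\psi^-\sim(1,0)^\top\ee^{-\ii kx/2}\quad(x\to-\infty),\qquad\psi^+\sim(0,1)^\top\ee^{\ii kx/2}\quad(x\to+\infty).
\]
After removal of the exponentials they are bounded and analytic in $\C_+$, and continuous up to $\R$. Put $a=\det(\psi^-,\psi^+)$. For real $k$, $\psi^\sharp:=\sigma_1\bar\psi$ is a solution whenever $\psi$ is, and
\begin{equation}\label{eq:scat}
\psi^-=a\psi^{+\sharp}+b\psi^+,\qquad|a|^2-|b|^2=1,\qquad r:=b/a,\qquad\nu:=-\tfrac1{2\pi}\ln(1-|r|^2).
\end{equation}
One has $|a|\ge1$ in $\C_+$. With $\mathcal H$ the Hilbert transform,
\begin{equation}\label{eq:trace}
\log a=\pi(\nu+\ii\mathcal H\nu)\ \text{ on }\R,\qquad\int\nu\,\dd k=\|q\|_{L^2}^2 .
\end{equation}

Define the Weyl functions and the normalized scattering solutions by
\[
f_+:=\psi_1^+/\psi_2^+,\qquad f_-:=\psi_2^-/\psi_1^-,\qquad\varphi^\pm:=\psi^\pm/a .
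\]
Then $|f_\pm|<1$ and $a=\psi_1^-\psi_2^+(1-f_+f_-)$. For real $k$ we have $|\psi^+_2|^{-2}=1-|f_+|^2$ and $|\psi_1^-|^{-2}=1-|f_-|^2$. It follows that
\begin{equation}\label{eq:DOS}
|\varphi^-|^2+|\varphi^+|^2=2\Gamma(x,k)\quad(k\in\R),\qquad\Gamma:=\re\frac{1+f_+f_-}{1-f_+f_-}.
\end{equation}
The function $\Gamma(x,\cdot)$ is positive and harmonic in $\C_+$. Its boundary value is the local spectral density.

\begin{lemma}\label{lem:DOS}
If $\|q\|_{L^1(x-h,x+h)}\le K$, then for all $u\in\R$,
\[
\int_\R\frac{\Gamma(x,k)\,\dd k}{1+h^2(k-u)^2}\le\frac{C(K)}h .
\]
\end{lemma}

\begin{proof}
Let $k=u+\ii\kappa$ and $\psi=\psi^+$. The differential equation gives
\begin{equation}\label{eq:N}
|\psi_2(x)|^2-|\psi_1(x)|^2=\kappa\int_x^\infty|\psi|^2\,\dd y,\qquad\big|\partial_x|\psi|^2\big|\le(\kappa+2|q|)|\psi|^2 .
\end{equation}
For $\kappa=1/h$ these imply $1-|f_+|^2\ge\ee^{-1-2K}$, and the same holds for $f_-$. Hence $\Gamma(x,u+\ii/h)\le C(K)$. Finally, a positive harmonic function dominates the Poisson integral of its boundary values.
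\end{proof}

The next lemma is known; compare \cite{TT}. We include its short proof.

\begin{lemma}\label{lem:L2}
The map $q\mapsto(r,\nu)$ extends continuously to $L^2$, with convergence in measure for $r$ and in $L^1$ for $\nu$. In particular $\int\nu\,\dd k=\|q\|_{L^2}^2$ for all $q\in L^2$.
\end{lemma}

\begin{proof}
Let $q^j\in L^1\cap L^2$ be a Cauchy sequence in $L^2$, and cut each $q^j$ at $x=\pm R$. The matrix $\left(\begin{smallmatrix}a&\bar b\\b&\bar a\end{smallmatrix}\right)$ is the product of the matrices of the three pieces. The middle factor converges uniformly in $k$ as $j\to\infty$, and by \eqref{eq:trace} it is bounded in measure uniformly in $j$ and $R$. By \eqref{eq:trace} and Kolmogorov's weak-type inequality for $\mathcal H$, the outer factors tend to $\mathbb I$ in measure as $R\to\infty$, uniformly in $j$. So $a^j$ and $b^j$ converge in measure.

For a product of two factors, $|a|\le|a_1||a_2|(1+|r_1||r_2|)$, and hence $\nu\le2(\nu_1+\nu_2)$. The function $\nu$ of the middle piece converges in $L^1$ by Scheff\'e's lemma, and those of the outer pieces are uniformly small in $L^1$. Thus $(\nu^j)$ is uniformly integrable and tight, and it converges in $L^1$.
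\end{proof}

\subsection{Total variation of the scattering data}\label{sec:var}
Write $\tilde r(k,t):=\ee^{-\ii k^2t}r(k,t)$.

\begin{prop}\label{prop:var}
Regular solutions of \eqref{eq:NLS} satisfy
\[
\int_\R\big(|\partial_t\tilde r|+|\partial_t\arg a|\big)\,\dd k\le C\varepsilon\,\mathcal D(q(t)).
\]
\end{prop}

\begin{proof}
Let $V=V(|q|^2)$. Equation \eqref{eq:NLS} is equivalent to
\begin{equation}\label{eq:ZC}
\mathbf A_t-\mathbf B_x+[\mathbf A,\mathbf B]=\begin{pmatrix}0&-\ii Vq\\\ii V\bar q&0\end{pmatrix}.
\end{equation}
For two solutions of $\psi_x=\mathbf A\psi$ with the same real $k$, put
\[
\langle\psi,\tilde\psi\rangle:=\int V\big(\bar q\psi_1\tilde\psi_1+q\psi_2\tilde\psi_2\big)\,\dd x .
\]
Apply variation of constants to the transfer matrix over $[-R,R]$, integrate in $t$, and let $R\to\infty$. This is permitted because $q\in C(\R;H^2\cap L^1)$. The result is
\[
a_t=-\ii\langle\psi^-,\psi^+\rangle,\qquad b_t=\ii k^2b+\ii\langle\psi^{+\sharp},\psi^-\rangle .
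\]
By \eqref{eq:scat}, $r_t-\ii k^2r=\ii\langle\varphi^-,\varphi^-\rangle$. Moreover,
\begin{align*}
\partial_t\arg a&=-\re\int V\,\frac{\bar qf_++qf_-}{1-f_+f_-}\,\dd x
=-\re\int Vq\,\frac{f_-(1-|f_+|^2)+\bar f_+(1-|f_-|^2)}{|1-f_+f_-|^2}\,\dd x\\
&=-\tfrac12\langle\varphi^-,\varphi^{-\sharp}\rangle-\tfrac12\langle\varphi^+,\varphi^{+\sharp}\rangle .
\end{align*}
In view of \eqref{eq:DOS}, it suffices to estimate $\int|\langle\varphi,\tilde\varphi\rangle|\,\dd k$ for solutions with $|\varphi|^2,|\tilde\varphi|^2\le2\Gamma$.

Decompose $V$ as in Lemma~\ref{lem:pieces}, and fix $J$. Let $\mathbf T(x,k)$ solve $\mathbf T_x=\mathbf A\mathbf T$ with $\mathbf T(x_J,k)=\mathbb I$, so that $\varphi(x)=\mathbf T(x)\varphi(x_J)$. The contribution of $V_J$ to $\langle\varphi,\tilde\varphi\rangle$ is at most $2\Gamma(x_J,k)\sum_{i,j}|\Xi_{ij}(k)|$, where
\[
\Xi_{ij}(k):=\int_J(\bar g_JX+g_JY)\,\dd x,\qquad X:=T_{1i}T_{1j},\qquad Y:=T_{2i}T_{2j}.
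\]
Drop the indices $i,j$. With $Z:=T_{1i}T_{2j}+T_{2i}T_{1j}$ we have $X_x=-\ii kX+qZ$ and $Y_x=\ii kY+\bar qZ$. Integrate by parts. The terms containing $Z$ cancel because $\bar g_Jq$ is real, and we obtain
\begin{equation}\label{eq:parts}
\ii(k+\xi_J)\Xi(k)=\int_J\Big(\overline{(g_J'-\ii\xi_Jg_J)}\,X-(g_J'-\ii\xi_Jg_J)\,Y\Big)\,\dd x .
\end{equation}

By \eqref{eq:mu}, $\|q\|_{L^1(J)}\le\mu_J^{1/2}\|q\|_{L^2(J)}\le1$. So $|\mathbf T|\le C$ for $x\in J$ and $k\in\R$. Write $\mathbf T=\ee^{-\ii k(x-x_J)\sigma_3/2}+\mathbf R$. The first Duhamel iterate of $\mathbf R$ consists of Fourier transforms of restrictions of $q$ and $\bar q$. Plancherel's theorem and Gronwall's inequality in $L^2(\dd k)$ therefore give
\[
\|\mathbf R(x,\cdot)\|_{L^2(\dd k)}\le C\|q\|_{L^2(J)},\qquad x\in J.
\]
Up to an error $\mathcal O(|\mathbf R|)$, each of $X,Y$ is either zero or a plane wave $\ee^{\mp\ii k(x-x_J)}$. Hence, for every $u\in L^2(J)$,
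\[
\Big\|\int_JuX\,\dd x\Big\|_{L^2(\dd k)}+\Big\|\int_JuY\,\dd x\Big\|_{L^2(\dd k)}\le C\|u\|_{L^2}+C\|u\|_{L^1}\|q\|_{L^2(J)}\le C\|u\|_{L^2}.
\]
Together with \eqref{eq:Carlson} and \eqref{eq:parts}, this gives
\[
\|\Xi\|_{L^1}\le C\|g_J\|_{L^2}^{1/2}\|g_J'-\ii\xi_Jg_J\|_{L^2}^{1/2}.
\]

It remains to insert the weight $\Gamma$. By \eqref{eq:mu} and Lemma~\ref{lem:DOS}, the integral of $\Gamma(x_J,\cdot)$ over any interval of length $1/\mu_J$ is at most $C/\mu_J$. The function $\Xi$ is entire of exponential type at most $\mu_J$. Summing over a partition of $\R$ into such intervals and using Bernstein's inequality, we find
\[
\int|\Xi(k)|\,\Gamma(x_J,k)\,\dd k\le C\big(\|\Xi\|_{L^1}+\mu_J^{-1}\|\partial_k\Xi\|_{L^1}\big)\le C\|\Xi\|_{L^1}.
\]
Now sum over $J$ and apply \eqref{eq:pieces}.
\end{proof}

\subsection{Convergence of the scattering data}\label{sec:limit}
Let $q$ be any $H^1$ solution. Apply Propositions~\ref{prop:Mor} and \ref{prop:var} to regular approximations of $q$. Then pass to the limit, using Lemma~\ref{lem:L2}, Kolmogorov's inequality, Fatou's lemma, and the continuity of $\mathcal J$. We find that $\mathcal J(q(t))$ is bounded and nondecreasing, that
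\begin{equation}\label{eq:L6}
\iint_{\R^2}|q|^6\,\dd x\,\dd t\le C,
\end{equation}
and that for $t_1<t_2$,
\begin{equation}\label{eq:BV}
\|\tilde r(t_2)-\tilde r(t_1)\|_{L^1}+\big\|\mathcal H\big(\nu(t_2)-\nu(t_1)\big)\big\|_{L^1}\le C\varepsilon\big(\mathcal J(q(t_2))-\mathcal J(q(t_1))\big)\le C\varepsilon .
\end{equation}
Hence $\tilde r(t)-r(0)$ converges in $L^1$ as $t\to+\infty$. This defines $r_+$ and proves the stated bound on $r_+-r(0)$.

Convergence of $r$ does not prevent $\nu$ from concentrating where $|r|$ approaches $1$. The second term in \eqref{eq:BV} rules this out.

\begin{prop}\label{prop:nu}
As $t\to+\infty$, $\nu(t)\to\nu_+$ in $L^1(\R)$. In particular, $\int\nu_+\,\dd k=M$.
\end{prop}

\begin{proof}
We use a classical fact \cite[Chapters II--III]{Gar}. If a real function $u$ and its transform $\mathcal Hu$ are both integrable, then $u+\ii\mathcal Hu$ belongs to the Hardy class of exponent one. Consequently $\mathcal H\mathcal Hu=-u$ and $\int u=\int\mathcal Hu=0$.

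By \eqref{eq:BV}, $u_t:=\mathcal H(\nu(t)-\nu(0))$ converges in $L^1$ to some $u$. So $\nu(t)-\nu(0)=-\mathcal Hu_t\to-\mathcal Hu$ in measure. Since $|r(t)|\to|r_+|$ in measure, it follows that $\nu_+=\nu(0)-\mathcal Hu$. Now $\nu(t)\ge0$ and $\int\nu(t)=M$, so $\nu_+\in L^1$ by Fatou's lemma. Thus $\mathcal Hu\in L^1$, and therefore $\int\mathcal Hu=0$. We conclude that $\int\nu_+=M$, and Scheff\'e's lemma finishes the proof.
\end{proof}

\subsection{The problem of Its as a blow-up limit}\label{sec:PC}
We need the solution of the parabolic cylinder problem \cite{Its}, in the form given in \cite[Section 3.4]{DMM}. Undoing the triangular deformations made there gives the following statement.

Let $0\le\varrho<1$ and $\nu_0=-\frac1{2\pi}\ln(1-\varrho^2)$. There is a bounded analytic matrix $\mathbf Y$ on $\C\setminus\R$ with $\det\mathbf Y=1$ and $\mathbf Y(\zeta)=\sigma_1\overline{\mathbf Y(\bar\zeta)}\sigma_1$, such that
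\[
\mathbf Y_+=\mathbf Y_-\begin{pmatrix}1-\varrho^2&-\varrho\ee^{-\ii\zeta^2}\\\varrho\ee^{\ii\zeta^2}&1\end{pmatrix}\ \text{ on }\R,\qquad\mathbf Y(\zeta)\zeta^{-\ii\nu_0\sigma_3}\to\mathbb I\ \text{ as }\zeta\to+\ii\infty .
\]
Moreover $\mathbf Z:=\mathbf Y\ee^{-\ii\zeta^2\sigma_3/2}$ satisfies
\begin{equation}\label{eq:Weber}
\frac{\dd\mathbf Z}{\dd\zeta}=\begin{pmatrix}-\ii\zeta&\beta\\\bar\beta&\ii\zeta\end{pmatrix}\mathbf Z,\qquad|\beta|^2=2\nu_0 .
\end{equation}

\begin{prop}\label{prop:blow}
Let $t_n\to+\infty$, and let $Q_n\in L^1\cap L^2$ have reflection coefficients $r_n(k)\ee^{\ii k^2t_n}$. Suppose that $r_n\to r_+$ in measure and that the corresponding functions $\nu_n$ converge to $\nu_+$ in $L^1$. Put $w_n(k)=t_n^{1/2}\ee^{-\ii t_nk^2}Q_n(-2t_nk)$. Then
\begin{equation}\label{eq:blow}
|w_n|\to\sqrt{\nu_+/2}\ \text{ in }L^2,\qquad\int_{|\eta|>\delta\sqrt{t_n}}|\hat w_n(\eta)|^2\,\dd\eta\to0\quad\text{for each }\delta>0 .
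\end{equation}
\end{prop}

\begin{proof}
We may pass to subsequences freely. For $k_0\in\R$ consider the potential
\[
U_n(y):=\ee^{\ii y^2/4}\,w_n\big(k_0-\tfrac12t_n^{-1/2}y\big).
\]
It is obtained from $Q_n$ by translation, dilation, modulation, and a constant phase. In terms of its spectral parameter $\zeta$, its scattering data are $a_n(k)$ and $r_n(k)\ee^{\ii\zeta^2}$, where $k=k_0+t_n^{-1/2}\zeta$.

By Kolmogorov's inequality, $a_n\to a_+:=\ee^{\pi(\nu_++\ii\mathcal H\nu_+)}$ in measure. Translation is continuous for local convergence in measure. So, along a subsequence and for almost every $k_0$,
\begin{equation}\label{eq:good}
a_n(k_0+t_n^{-1/2}\zeta)\to a_+(k_0),\qquad r_n(k_0+t_n^{-1/2}\zeta)\to r_+(k_0)\qquad\text{for a.e. }\zeta\in\R .
\end{equation}
Fix such a $k_0$, and write $r_+(k_0)=\varrho\ee^{\ii\omega}$ with $\varrho<1$. We claim:
\begin{quote}
If $U_n\rightharpoonup U$ weakly in $L^2_{\rm loc}$ along a subsequence, then $U(y)=\alpha\ee^{\ii y^2/4}$ for a constant $\alpha$ with $|\alpha|^2=\nu_+(k_0)/2$.
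\end{quote}

Let $\varphi_n^\pm$ be the normalized scattering solutions of $U_n$. Let $\mathbb H_\pm$ be the space of functions $u$ for which $u/(\zeta\pm\ii)$ lies in the Hardy class of exponent two in $\C_\pm$. For each $y$, the matrices $(\varphi_n^-,\varphi_n^+)\ee^{\ii\zeta y\sigma_3/2}$ are bounded in $\mathbb H_+$, by \eqref{eq:DOS} and Lemma~\ref{lem:DOS}. Pass to a subsequence that converges weakly for $y=0$. The transfer matrices of $U_n$ converge locally uniformly to those of $U$, by the Arzel\`a-Ascoli theorem. So the convergence holds for all $y$, and the limits $\varphi^\pm$ solve the Zakharov-Shabat equation with potential $U$.

Since $|1/a_n|\le1$, \eqref{eq:good} gives $1/a_n\to1/a_+(k_0)$ in $\C_+$. Hence
\[
\mathbf M(y,\zeta):=(\varphi^-,a_+(k_0)\varphi^+)\ee^{\ii\zeta y\sigma_3/2}
\]
lies in $\mathbb H_+$ and has determinant one. Extend it to $\C_-$ by $\mathbf M(y,\zeta)=\sigma_1\overline{\mathbf M(y,\bar\zeta)}\sigma_1$. On the real axis, \eqref{eq:scat} reads
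\[
a_n^{-1}\varphi_n^-=(\bar a_n/a_n)\varphi_n^{+\sharp}+r_n\ee^{\ii\zeta^2}\varphi_n^+ .
\]
This relation is linear, and its coefficients are bounded and converge almost everywhere. It therefore survives the weak limit. Together with its conjugate it gives
\[
\mathbf M_+=\mathbf M_-\begin{pmatrix}1-\varrho^2&-\varrho\ee^{-\ii(\omega+\zeta^2+\zeta y)}\\\varrho\ee^{\ii(\omega+\zeta^2+\zeta y)}&1\end{pmatrix}.
\]

The matrix $\mathbf Y(\zeta+\frac12y)\ee^{\ii(\omega-y^2/4)\sigma_3/2}$ has the same jump and a bounded inverse. Thus
\[
\mathbf M=\mathbf C\,\mathbf Y(\zeta+\tfrac12y)\,\ee^{\ii(\omega-y^2/4)\sigma_3/2},
\]
where $\mathbf C\in\mathbb H_\pm$ has equal boundary values from both sides. Then $(\mathbf C(\zeta)-\mathbf C(\ii))/(\zeta-\ii)$ lies in the Hardy classes of both half-planes, so it vanishes. Hence $\mathbf C$ depends only on $y$, and $\mathbf M$ is bounded in $\zeta$.

The function $f_+$ of $U_n$ satisfies $f_y=-\ii\zeta f+U_n-\bar U_nf^2$ with $|f|<1$, and $f_-$ satisfies a similar equation. Integration over a unit interval gives
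\[
|f_\pm(y,\ii\kappa)|\le\ee^{-\kappa}+2\kappa^{-1/2}\|U_n\|_{L^2(y-1,y+1)} .
\]
So the off-diagonal entries of $\mathbf M(y,\ii\kappa)$ tend to zero as $\kappa\to+\infty$, and $\mathbf C$ is diagonal. Its symmetry and determinant force $\mathbf C=\ee^{\ii\theta(y)\sigma_3/2}$ with $\theta$ real. Consequently
\[
\mathbf M\ee^{-\ii\zeta y\sigma_3/2}=\ee^{\ii\theta(y)\sigma_3/2}\,\mathbf Z(\zeta+\tfrac12y)\,\ee^{\ii(\zeta^2+\omega)\sigma_3/2}.
\]
The left side solves the Zakharov-Shabat equation with potential $U$. Differentiating the right side by \eqref{eq:Weber} gives $\theta'=y/2$ and $U=\frac12\beta\ee^{\ii\theta}$. This proves the claim.

Let $\chi(s)=\max(1-|s|,0)$, so that $0\le\hat\chi\le1$. Let $v_n$ be the convolution of $w_n$ with $t_n^{1/2}\chi(t_n^{1/2}\,\cdot)$. For $\Lambda>0$ put $S_n=\{(|w_n|^2)^*\le\Lambda\}$. The complement of $S_n$ has measure at most $C/\Lambda$. Along the indices $n$ with $k_0\in S_n$, the potentials $U_n$ are bounded in $L^2_{\rm loc}$. The claim then shows that
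\[
\mathbf 1_{S_n}\big(|v_n|-\sqrt{\nu_+/2}\,\big)\to0\quad\text{almost everywhere}.
\]
As $\Lambda$ is arbitrary, $|v_n|\to\sqrt{\nu_+/2}$ locally in measure.

By \eqref{eq:trace}, $\|w_n\|^2_{L^2}=\frac12\int\nu_n\to\frac12\int\nu_+$. Also $\|v_n\|_{L^2}\le\|w_n\|_{L^2}$. So Fatou's lemma implies that $\|v_n\|_{L^2}^2$ has the same limit. Hence $|v_n|\to\sqrt{\nu_+/2}$ in $L^2$, and
\[
\int\big(1-\hat\chi(t_n^{-1/2}\eta)^2\big)|\hat w_n(\eta)|^2\,\dd\eta\to0 .
\]
This is the second assertion in \eqref{eq:blow}. It also gives $w_n-v_n\to0$ in $L^2$, and hence the first.
\end{proof}

We can now prove (a) and (b). Given $t_n\to+\infty$, choose $Q_n\in L^1\cap L^2$ with $\|Q_n-q(t_n)\|_{L^2}\to0$. By Lemma~\ref{lem:L2} and Section~\ref{sec:limit}, we can take $Q_n$ so close to $q(t_n)$ that Proposition~\ref{prop:blow} applies. So \eqref{eq:blow} holds for $w(\cdot,t_n)$. This proves (a) and the first part of (b).

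With $u(\cdot,t):=\ee^{-\ii t\partial_x^2}q(\cdot,t)$, the formula for the free propagator reads
\[
w(k,t)=(4\pi\ii)^{-1/2}\int\ee^{\ii ky}\ee^{\ii y^2/(4t)}u(y,t)\,\dd y .
\]
By \eqref{eq:blow}, the mass of $u$ in $|y|>\delta\sqrt t$ tends to zero for each $\delta>0$. So the factor $\ee^{\ii y^2/(4t)}$ may be dropped at the cost of $o(1)$ in $L^2$. Since $\hat u=\ee^{\ii k^2t}\hat q$, this completes the proof of (b).

\subsection{The logarithmic phase}\label{sec:phase}
It suffices to prove (c) for $\lambda>1$, along a subsequence of any sequence $T=T_n\to+\infty$. For $1\le s\le\lambda$ and $k_0\in\R$, put
\[
U_n(y,s):=s^{-1/2}\ee^{\ii y^2/(4s)}\,w\Big(k_0-\frac{y}{2s\sqrt T},\,Ts\Big).
\]
This is a Galilean transform and dilation of $q$. It solves the cubic equation with the additional term $TV(|U_n|^2/T)U_n$, whose modulus is at most $\varepsilon|U_n|^5/T$. We compare it with the exact solution
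\[
U_\infty(y,s):=\sqrt{\nu_+(k_0)/2}\;s^{-1/2-\ii\nu_+(k_0)}\ee^{\ii y^2/(4s)}
\]
of the cubic equation. Let $\omega_n(s)$ be the unimodular number with the same argument as $s^{\ii\nu_+(k_0)}w(k_0,Ts)$; take $\omega_n(s)=1$ if $w(k_0,Ts)=0$. By (a), (b), and \eqref{eq:L6}, for each $s$ and $R$,
\[
\int\!\!\int_{-R}^R|U_n-\omega_nU_\infty|^2\,\dd y\,\dd k_0\to0,\qquad\frac1T\int\!\!\int_1^\lambda\!\!\int\ee^{-|y|}|U_n|^6\,\dd y\,\dd s\,\dd k_0\le C\iint_{t\ge T}|q|^6\to0 .
\]
The first limit may also be integrated in $s$. Hence, along a subsequence and for almost every $k_0$:
\begin{itemize}
\item $U_n-\omega_nU_\infty\to0$ in $L^2_{\rm loc}(\R\times[1,\lambda])$;
\item the same holds in $L^2_{\rm loc}(\dd y)$ for almost every $s$, and for $s=1$ and $s=\lambda$;
\item $T^{-1}\iint\ee^{-|y|}|U_n|^6\,\dd y\,\dd s\to0$.
\end{itemize}
Fix such a $k_0$ with $\nu_+(k_0)>0$. We must show that $\omega_n(\lambda)-\omega_n(1)\to0$.

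The convergence just obtained does not control the cubic term. We therefore pass to the Weyl function, whose evolution is only quadratic in the potential. For $U\in L^2_{\rm loc}$ let $\psi$ be the solution, at spectral parameter $\ii$, that is square integrable at $+\infty$. It is unique up to a factor, because Dirac systems are in the limit point case. By \eqref{eq:N}, $f=\psi_1/\psi_2$ is the unique solution of
\begin{equation}\label{eq:Ric}
f_y=f+U-\bar Uf^2,\qquad|f|\le1 .
\end{equation}
By the Arzel\`a-Ascoli theorem, $f$ depends continuously on $U\in L^2_{\rm loc}$. Let $f_n$ and $f_\infty$ correspond to $U_n$ and $U_\infty$. Then $f_n-\omega_nf_\infty\to0$ locally uniformly in $y$, for the values of $s$ listed above.

Put $\mathcal G:=f_s-(B_{12}+2B_{11}f-B_{21}f^2)$. By \eqref{eq:ZC}, the $y$-derivative of $\psi_2^2\mathcal G$ is bounded by $|\psi|^2$ times the additional term in the equation. Integrating from $+\infty$ gives $\mathcal G_\infty=0$ and
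\[
|\mathcal G_n(y)|\le\frac{\varepsilon}{T|\psi_2(y)|^2}\int_y^\infty|U_n|^5|\psi|^2\,\dd y'.
\]
(For $U_\infty$ we use the exponential decay of $\psi$. For $U_n$ we argue first with regular solutions.) By \eqref{eq:N}, $\int_{y+j}^\infty|\psi|^2\le\ee^{-j}|\psi_2(y)|^2$ for $j\ge0$. On a unit interval $I$, the function $g=|\psi|^2/\int_I|\psi|^2$ has integral one and satisfies $|g'|\le(1+2|U_n|)g$. With norms taken on $I$, H\"older's inequality gives $\|g\|_\infty\le2+2\|U_n\|_6\|g\|_\infty^{1/6}$. Therefore
\[
\int_I|U_n|^5g\le\|U_n\|_6^5\|g\|_\infty^{5/6}\le C(1+\|U_n\|_6^6).
\]
Summing over unit intervals, we obtain
\[
|\mathcal G_n(y)|\le\frac{C\varepsilon}T\Big(1+\int_y^\infty\ee^{y-y'}|U_n|^6\,\dd y'\Big).
\]
Thus $\mathcal G_n\to0$ in $L^1_{\rm loc}(\R\times[1,\lambda])$.

Using \eqref{eq:Ric} to rewrite the term $\bar U_yf^2$, the evolution equation takes the form
\[
f_s=\ii(U+\bar Uf^2)_y+\ii f+\ii U-2\ii|U|^2f-3\ii\bar Uf^2-2\ii\bar Uf(U-\bar Uf^2)+\mathcal G .
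\]
This holds in the sense of distributions, and it extends to $H^1$ solutions by approximation. Apart from $\mathcal G$, each term has degree at most two in $U,\bar U$. Each such term is also multiplied by $\omega$ when $(U,f)$ is replaced by $(\omega U,\omega f)$ with $|\omega|=1$.

Fix a nonzero $\chi\in C_c^\infty(\R)$ with $\chi\ge0$, and set
\[
z_n(s):=\int\chi\bar f_\infty f_n\,\dd y,\qquad z(s):=\int\chi|f_\infty|^2\,\dd y .
\]
The function $f_\infty$ is smooth. By \eqref{eq:Ric} it does not vanish on any interval, so $z>0$ on $[1,\lambda]$. The convergence established above gives
\[
z_n-\omega_nz\to0\quad\text{and}\quad\frac{\dd z_n}{\dd s}-\omega_n\frac{\dd z}{\dd s}\to0\qquad\text{in }L^1(1,\lambda),
\]
and the first limit holds also at $s=1$ and $s=\lambda$. Therefore $\frac{\dd}{\dd s}(z_n/z)\to0$ in $L^1(1,\lambda)$, and $\omega_n(\lambda)-\omega_n(1)\to0$.

This holds for almost every $k_0$ with $\nu_+(k_0)>0$. Together with (a) and dominated convergence it yields (c). The proof of Theorem~\ref{thm:main} is complete.

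\subsection*{Remark}
The hypothesis $F'\ge0$ was used only to bound $q$ in $H^1$ and to obtain $P(\rho)\ge c_0\rho^2$ on the range of $|q|^2$. Both properties hold for small $H^1$ data whenever $F\in C^2$, $F(0)=0$, and $F'(0)=2$. So Theorem~\ref{thm:main} also covers small finite-energy solutions when the higher-order terms are focusing. The estimate \eqref{eq:BV} holds for negative times too. It gives a second limit $r_-$ as $t\to-\infty$, with $\|r_+-r_-\|_{L^1}\le C\varepsilon$; for the integrable equation $r_+=r_-$. Finally, the quintic power is exactly critical in Lemma~\ref{lem:pieces}. Perturbations $|q|^\ell q$ with $2<\ell<4$ are not covered by the present argument.

\end{document}
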